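\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\def\bbC{{\mathbb C}}
\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\bbN{{\mathbb N}}
\def\bbT{{\mathbb T}}
\def\h{{\cal H}}
\def\calt{{\cal T}}
\def\Sym{{\rm Sym}}
\def\pr{{\rm pr}}
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1}. {\it #2}\par\medskip}
\newcommand{\eop}{\hfill$\dashv$\par\medskip}

\begin{document}
\title{\textbf{The Complexity of Orbit Equivalence\\ for Non-Amenable Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle\thispagestyle{empty}

Let $\Gamma$ be a countable group and $(X,\mu)$ a non-atomic standard probability space. The measure preserving actions of $\Gamma$ on $(X,\mu)$ form a Polish space $A(\Gamma,X,\mu)$, in which the free, mixing actions form a Borel set (see Kechris \cite{K}). Two free, ergodic actions are {\it conjugate} if some measure space isomorphism intertwines them, {\it orbit equivalent} (OE) if some measure space isomorphism sends orbits onto orbits, and {\it von Neumann equivalent} if their crossed products $L^\infty(X)\rtimes\Gamma$ are isomorphic. Each of these conditions implies the next.

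Given a Borel action of a Polish group $G$ on a standard Borel space $P$, we write $E^P_G$ for the relation of lying in the same orbit. We call an equivalence relation {\it complete} if it is Borel reducible to some $E^P_G$ and every $E^P_G$ is Borel reducible to it. Isometry of Polish metric spaces (Gao-Kechris \cite{GK}) and isomorphism of separable $C^*$-algebras (Sabok \cite{Sa}) are examples.

The free, ergodic actions of an infinite amenable group are all OE (Dye, Ornstein-Weiss \cite{OW}). For non-amenable $\Gamma$ there are uncountably many OE classes. This was shown by Epstein \cite{E}, following Gaboriau-Popa \cite{GP}, Ioana \cite{I2} and Gaboriau-Lyons \cite{GL}. Ioana-Kechris-Tsankov \cite[Theorem 5]{IKT}, in joint work with Epstein, then proved that on the free, mixing actions $E_0$ is Borel reducible to OE and OE is not classifiable by countable structures. Later Gardella-Lupini \cite{GaL}, extending Epstein-T\"ornquist \cite{ET}, showed that none of the three relations above is Borel on the free, weakly mixing actions. These arguments use families of actions in which the OE class determines the parameter only up to countably many possibilities. Here we determine the exact complexity.

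\stm{Theorem 1}{Let $\Gamma$ be a non-amenable countable group. For every Borel action of a Polish group $G$ on a standard Borel space $P$, there is a Borel map $p\mapsto b_p$ from $P$ to the free, measure preserving, mixing actions of $\Gamma$ such that the following are equivalent:

(i) $pE^P_Gp'$,

(ii) $b_p,b_{p'}$ are conjugate,

(iii) $b_p,b_{p'}$ are {\rm OE},

(iv) $b_p,b_{p'}$ are von Neumann equivalent.

\noindent Conjugacy, {\rm OE} and von Neumann equivalence of free, measure preserving, mixing actions of $\Gamma$ are all complete.}

Since $E_0$, turbulent actions and isomorphism of countable graphs all give relations of the form $E^P_G$, this contains the results on non-amenable groups just quoted. The method also applies to single transformations.

\stm{Theorem 2}{Conjugacy of ergodic, measure preserving transformations is complete.}

This proves a conjecture of Sabok and answers the corresponding question for ergodic transformations; both are recorded in \cite{B}. The relation was known to be non-classifiable by countable structures (Foreman-Weiss \cite{FW}) and non-Borel (Foreman-Rudolph-Weiss \cite{FRW}), and Foreman has announced that graph isomorphism reduces to it.

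In Section 1, we show that the topology of any Polish group can be controlled by actions on countable trees. One consequence is the following.

\stm{Theorem 3}{Every Polish group is a topological quotient of a closed subgroup of the unitary group of a separable Hilbert space.}

This answers a question of Kechris, whose abelian case is due to Gao-Pestov \cite{GaP}. Sabok \cite[Question 9.3]{Sa} asked whether the unitary group induces a complete equivalence relation, and Section 5, {\bf (A)} shows, together with Theorem 1, that it does. Ding-Li-Peng \cite{DLP} recently found a different non-universal Polish group with this property.

In Section 2, we use the trees to reduce any $E^P_G$ to equivalence of product measures modulo a closed permutation group. In Section 3, we record samples from such a measure in the eigenvalues of the ergodic components of a transformation, and we co-induce to $\Gamma$. The measure class can then be recovered from any orbit equivalence that sends this transformation into a countable list fixed in advance. In Section 4, we use relative property (T) to find a single list that serves for all orbit equivalences. Theorems 1 and 2 are proved in Section 5.

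\medskip
{\bf Remark.} Null sets are discarded without comment, and actions on probability spaces are measure preserving. The orbit relation of an action of $\Gamma$ on $X$ is $E^X_\Gamma$, and $[F]$ is the full group of $F$. The circle $\bbT$ is written multiplicatively. A permutation $\tau$ of a set acts on functions on that set by $\tau\xi=\xi\circ\tau^{-1}$.

\section{Polish groups and countable trees}

{\bf (A)} For a countable set $W$, we give its symmetric group $\Sym(W)$ the topology of pointwise convergence. We write $\Vert\cdot\Vert$ for the $\ell^2$-norm on $\bbR^W$, allowing the value $\infty$.

\stm{Theorem 1.1}{Let $G$ be a Polish group. There are a group $\Lambda$ acting on a countable set $W$, a surjective homomorphism $q:\Lambda\rightarrow G$ and $a\in[0,1]^W$ with $\Vert a\Vert=\infty$ such that:

(i) $\Vert wa-a\Vert<\infty$ for all $w\in\Lambda$,

(ii) if $w_k\in\Lambda$ converge pointwise on $W$ to $\tau\in\Sym(W)$ and $\Vert w_ka-\tau a\Vert\rightarrow0$, then $q(w_k)$ converges in $G$.}

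We need a standard fact, familiar from the Weyl-von Neumann theorem.

\stm{Lemma 1.2}{Let $(x_n),(y_n)$ be sequences with the same closure in a metric space (infinite distances are allowed), and suppose that each repeats all of its terms infinitely often. Then for any $\epsilon>0$ there is $\sigma\in\Sym(\bbN)$ with $\sum_nd(x_n,y_{\sigma(n)})<\epsilon$.}

{\bf Proof}. Go back and forth. At step $k\geq1$, match the least unused index on one side with an unused index on the other side, so that the two terms are at distance $<2^{-k}\epsilon$.\eop

{\bf Proof of 1.1}. Fix a compatible left-invariant metric $d\leq1$ on $G$. Take a countable set $V$ and a map $z:V\rightarrow G$ with dense range, all of whose non-empty fibers are infinite, and with $z(v_0)=1$ for some $v_0$. By 1.2, for each $g\in G$ we can choose $\sigma_g\in\Sym(V)$ with
\[
d(gz(v),z(\sigma_gv))\rightarrow0\quad\text{as }v\rightarrow\infty .
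\]
Let $\Lambda$ be the free group with basis $\{\hat g:g\in G\}$. Define homomorphisms $q:\Lambda\rightarrow G$ and $\sigma:\Lambda\rightarrow\Sym(V)$ by $q(\hat g)=g$ and $\sigma(\hat g)=\sigma_g$, and put
\[
e(w,v)=d(q(w)z(v),z(\sigma(w)v)),\qquad e(w)=\sup_ve(w,v)\leq1 .
\]
By left-invariance,
\begin{equation}
e(ww',v)\leq e(w,\sigma(w')v)+e(w',v),\qquad e(w^{-1},\sigma(w)v)=e(w,v).
\end{equation}
In particular, $e(ww')\leq e(w)+e(w')$.

For $m\geq1$, the set $B_m(g)=\{v:e(\hat g,v)>2^{-m}\}$ is finite. Since the fibers of $z$ are infinite, there are finite sets $K_1(g)\subseteq K_2(g)\subseteq\dots$ with $B_m(g)\subseteq K_m(g)$, such that for each $v\in B_m(g)$ there are $v',v''\in K_m(g)\setminus B_m(g)$ with
\begin{equation}
z(\sigma_gv')=z(\sigma_gv),\qquad z(v'')=z(v).
\end{equation}
The {\it $m$-type} of $g$ is the sequence $(B_j(g),K_j(g),\sigma_g|K_j(g))_{j\leq m}$. There are only countably many $m$-types.

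Let $g,h$ have the same $m$-type, let $K=K_m(g)$ and let $y\in\Lambda$. An {\it $m$-pinch around $y$} is an expression of one of the forms

\smallskip
(a) $x=\hat gy\hat h^{-1}$, where $\sigma(y)$ fixes $K$ pointwise,

(b) $x=\hat g^{-1}y\hat h$, where $\sigma(x)$ fixes $K$ pointwise.

\medskip
{\bf Claim}. {\it If $x$ is an $m$-pinch around $y$, then $e(x)\leq e(y)+2\cdot2^{-m}$.}

\medskip
{\bf Proof}. Put $B=B_m(g)=B_m(h)$. In case (a), we have by (1)
\[
e(x,\sigma_hv)\leq e(\hat g,\sigma(y)v)+e(y)+e(\hat h,v).
\]
If $v\notin B$, then $\sigma(y)v\notin B$, and this is the required bound. If $v\in B$, take $v'$ as in (2). Since $\sigma_g,\sigma_h$ agree on $K$, the points $\sigma_hv,\sigma_hv'$ are both fixed by $\sigma(x)$ and have the same image under $z$. So $e(x,\sigma_hv)=e(x,\sigma_hv')$, which has already been bounded.

In case (b), we have $e(x,v)\leq e(\hat g,\sigma(x)v)+e(y)+e(\hat h,v)$. If $v\notin B$, then $\sigma(x)v\notin B$ and we are done. If $v\in B$, then $\sigma(x)$ fixes $v$ and $v''$, so $e(x,v)=e(x,v'')$, and $v''\notin B$. This proves the claim.

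\medskip
Let $H_m$ be the HNN extension of the abstract group $\Sym(V)$ which has one stable letter $t_c$ for each $m$-type $c$, with $t_c$ commuting with the pointwise stabilizer of the set $K_m$ listed in $c$. These stabilizers have countable index, so the Bass-Serre tree $T_m$ of $H_m$ is countable. It is also infinite. Let $o_m$ be its base vertex. Define $\psi_m:\Lambda\rightarrow H_m$ by $\psi_m(\hat g)=\sigma_gt_c$, where $c$ is the $m$-type of $g$. Then $\Lambda$ acts on $T_m$, and $\ell_m(w)={\rm dist}(o_m,wo_m)$ is at most the word length $|w|$.

Suppose that
\begin{equation}
w=y_0x_1y_1\cdots x_ny_n,
\end{equation}
where each $x_i$ is a letter $\hat g^{\pm1}$ and each block $y_i$ satisfies $\psi_m(y_i)=\sigma(y_i)$. By Britton's Lemma (see \cite[IV.2]{LS}), either $n=\ell_m(w)$ or some $x_iy_ix_{i+1}$ is an $m$-pinch around $y_i$. Also an $m$-pinch $x$ around $y$ is a $j$-pinch for every $j\leq m$, so for such $j$, $\psi_j(y)=\sigma(y)$ implies $\psi_j(x)=\sigma(x)$.

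Now fix $w$ and $M\geq1$, and start from (3) with $n=|w|$ and trivial blocks. For $m=M,M-1,\dots,1$ in turn, do the following as long as possible: find an $m$-pinch $x_iy_ix_{i+1}$ and make $y_{i-1}x_iy_ix_{i+1}y_{i+1}$ into a single block. Throughout stage $m$, all blocks satisfy $\psi_j(y)=\sigma(y)$ for $j\leq m$. So exactly $\ell_m(w)$ letters remain when this stage ends. By the claim, stage $m$ increases $\sum_ie(y_i)$ by at most $2^{-m}$ times the number of letters it removes. Each of the final $\ell_1(w)$ letters has $e\leq1$, so
\[
e(w)\leq\ell_1(w)+\sum_{m=1}^{M-1}2^{-m}\ell_{m+1}(w)+2^{-M}|w| .
\]
Letting $M\rightarrow\infty$, we get $e(w)\leq\sum_{m\geq1}2^{1-m}\ell_m(w)$.

Let $W$ be the disjoint union of $V$, on which $\Lambda$ acts by $\sigma$, and the sets of oriented edges of the trees $T_m$. Let $a$ be $2^{-m/2}$ on the edges of $T_m$ that point towards $o_m$, and $0$ elsewhere. Then $\Vert a\Vert=\infty$. The functions $a,wa$ differ on exactly $2\ell_m(w)$ oriented edges of $T_m$, so
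\[
\Vert wa-a\Vert^2=\sum_m2^{1-m}\ell_m(w)\leq2|w| .
\]
This gives (i). It also shows that if $wv_0=w'v_0$, then
\[
d(q(w),q(w'))=e(w^{-1}w',v_0)\leq\Vert wa-w'a\Vert^2 .
\]

So for $w_k,\tau$ as in (ii), the sequence $q(w_k)$ is $d$-Cauchy. Moreover $\eta=\tau^{-1}a-a$ is in $\ell^2(W)$ and $a=\tau a+\tau\eta$, so
\[
\Vert w_k^{-1}a-\tau^{-1}a\Vert=\Vert a-w_ka-w_k\eta\Vert\leq\Vert\tau a-w_ka\Vert+\Vert\tau\eta-w_k\eta\Vert\rightarrow0 .
\]
Thus $q(w_k)^{-1}$ is $d$-Cauchy as well. As the metric $d(g,h)+d(g^{-1},h^{-1})$ is complete, $q(w_k)$ converges.\eop

{\bf Remark 1.3}. Estimating a word through nested cancellations is an idea from the theory of Graev metrics, on which Ding's surjectively universal Polish group \cite{D} is based. The point above is that the estimate is dominated by distances in countable trees.

\medskip
{\bf (B) Proof of Theorem 3}. Let $\bar\Lambda$ be the closure of the subgroup $\{(wa-a,w):w\in\Lambda\}$ of $\ell^2(W)\rtimes\Sym(W)$. If $(w_ka-a,w_k)\rightarrow(\eta,\tau)$, then $\eta=\tau a-a$, so $q(w_k)$ converges by 1.1. Interleaving two sequences shows that the limit depends only on $(\eta,\tau)$. Hence $q$ induces a continuous homomorphism of $\bar\Lambda$ onto $G$, which is open since both groups are Polish.

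Finally, $\bar\Lambda$ is a closed subgroup of the isometry group of real Hilbert space. That group embeds topologically in the unitary group of the Hilbert space associated with the positive-definite kernel $\exp(-\Vert\xi-\eta\Vert^2)$, and a Polish subgroup of a Polish group is closed.\eop

\section{Measure classes}

Let $I$ be a countable set. Then $\Sym(I)$ acts on $2^I$ and thus on the measures on $2^I$. We write $\sim$ for equivalence of measures and $\perp$ for singularity.

\stm{Theorem 2.1}{For every $E^P_G$, there are a countably infinite set $I$, a closed subgroup $L\leq\Sym(I)$ and a Borel family $(m_p)_{p\in P}$ of fully supported probability measures on $2^I$ such that:

(i) if $pE^P_Gp'$, then $\lambda m_p\sim m_{p'}$ for some $\lambda\in L$,

(ii) otherwise, $\lambda m_p\perp m_{p'}$ for all $\lambda\in L$.}

{\bf Proof}. By Becker-Kechris \cite[5.2.1]{BK}, we can take $P$ to be Polish and the action to be continuous. Fix a basis $(U_i)$ for $P$. Let $\Lambda,q,a$ and $W=\{e_0,e_1,\dots\}$ be as in 1.1. Let $\Sym(W)$ act on $J=W^{<\bbN}\times\bbN$ through the first factor. For $j=(\bar e,i)\in J$, with $\bar e$ of length $k$, put
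\begin{align*}
\Lambda(p,j)&=\{w\in\Lambda:w(e_0,\dots,e_{k-1})=\bar e\ \ \&\ \ q(w)^{-1}p\in U_i\},\\
A(p,j)&=\{0\}\cup\{wa:w\in\Lambda(p,j)\}.
\end{align*}
Note that $A(q(u)p,uj)=uA(p,j)$ for $u\in\Lambda$.

Map $\Lambda$ to the separable space $\Sym(W)\times\ell^2(W)\times G$ by $w\mapsto(w,wa-a,q(w))$. Choose a sequence $(w_n)$ in $\Lambda$ whose image is dense in that of $\Lambda$, which contains $1$, and which repeats all of its terms infinitely often. Let $\xi_p(j,2n)=w_na$ if $w_n\in\Lambda(p,j)$, and let $\xi_p(j,n)=0$ in all other cases. Membership in $\Lambda(p,j)$ is an open condition on the triple above. So $(\xi_p(j,n))_n$ is $\Vert\cdot\Vert$-dense in $A(p,j)$, and it repeats all of its terms infinitely often.

Put $I=W\times J\times\bbN$ and view $\xi_p$ as an element of $[0,1]^I$. It is a Borel function of $p$. Let $L$ be the closed group of all permutations of $I$ of the form
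\[
\lambda(e,j,n)=(\tau e,\tau j,\sigma_j(n)),\qquad\tau\in\Sym(W),\ \sigma_j\in\Sym(\bbN).
\]
For such $\lambda$,
\begin{equation}
\Vert\lambda\xi_p-\xi_{p'}\Vert^2=\sum_{j,n}\Vert\tau\xi_p(j,n)-\xi_{p'}(\tau j,\sigma_j(n))\Vert^2 .
\end{equation}
Let $m_p$ be the product measure on $2^I$ under which the coordinates take the value $1$ with probabilities $(1+\xi_p)/3$. These lie in $[\frac13,\frac23]$, so by Kakutani's Theorem $\lambda m_p\sim m_{p'}$ if (4) is finite, and $\lambda m_p\perp m_{p'}$ otherwise. It remains to check that $pE^P_Gp'$ iff (4) is finite for some $\lambda\in L$.

If $p'=q(u)p$, let $\tau$ be the permutation given by $u$. The sequences $(\tau\xi_p(j,n))_n$ and $(\xi_{p'}(\tau j,n))_n$ are both dense in $A(p',\tau j)$. Apply 1.2 to them with $\epsilon_j>0$, where $\sum_j\epsilon_j\leq1$, to obtain $\sigma_j$ for which (4) is finite.

Conversely, suppose that (4) is finite. Given $k\geq1$, choose $U_i\ni p$ of diameter $<1/k$ and let $j=((e_0,\dots,e_{k-1}),i)$. Then $\xi_p(j,n)=a$ for infinitely many $n$, so some element of $A(p',\tau j)$ is within $1/k$ of $\tau a$. As $\Vert\tau a\Vert=\infty$, this element is $u_ka$ for some $u_k\in\Lambda(p',\tau j)$. Thus $u_k\rightarrow\tau$ pointwise, $\Vert u_ka-\tau a\Vert\rightarrow0$ and $q(u_k)^{-1}p'\rightarrow p$. By 1.1, $q(u_k)$ has a limit $g$, and then $g^{-1}p'=p$.\eop

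\section{Co-induced actions and eigenvalues}

{\bf (A)} We recall Epstein's construction, in the notation of \cite[Section 3]{IKT}. Let $\Gamma$ act freely and ergodically on $(X,\mu)$ and put $F=E^X_\Gamma$. Let a countable group $\Delta$ act freely on $X$ with $E=E^X_\Delta\subseteq F$. Fix Borel maps $C_n:X\rightarrow X$, $n\in N$, with $C_0={\rm id}$, such that $(C_n(x))_{n\in N}$ lists one point from each $E$-class in $[x]_F$. For $xFx'$, define $\pi=\pi(x,x')\in\Sym(N)$ and $\bar\delta=\bar\delta(x,x')\in\Delta^N$ by
\[
\bar\delta_n\cdot C_{\pi^{-1}(n)}(x)=C_n(x').
\]
Given an action of $\Delta$ on $(Y,\nu)$, every $T\in[F]$ has a {\it lift} to the space $Z=(X\times Y^N,\mu\times\nu^N)$, namely
\[
\tilde T(x,\bar y)=(Tx,(\bar\delta_n\cdot\bar y_{\pi^{-1}(n)})_n),\qquad\pi=\pi(x,Tx),\ \bar\delta=\bar\delta(x,Tx).
\]
The lifts of the elements of $\Gamma$ form the {\it co-induced action}. It is free, and $\tilde T$ is the unique element of its full group that lies over $T$ under the projection $\pr:Z\rightarrow X$. We will use the following consequence of the definition.

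\medskip
$(*)$ {\it The point of the orbit of $(x,\bar y)$ that lies over $\delta\cdot C_n(x)$ has $\delta\cdot\bar y_n$ as its $0$th $Y$-coordinate.}

\medskip
For the rest of this section, $\Delta=\bbZ^2$, with generators $s,t$, and $\calt\subseteq[F]$ is a countable set. An orbit equivalence $\theta:Z\rightarrow Z'$ between two co-induced actions is {\it $\calt$-controlled} if $\theta\tilde t\theta^{-1}$ is conjugate, within the full group of $Z'$, to $\tilde T$ for some $T\in\calt$.

\stm{Theorem 3.1}{In the above setting, for every $E^P_G$ there are a Borel action of $\bbZ^2$ on a standard Borel space $Y$ and a Borel family $(\nu_p)_{p\in P}$ of invariant, non-atomic probability measures on $Y$, for each of which $s$ is mixing, such that the co-induced actions $b_p$ on $Z_p=(X\times Y^N,\mu\times\nu_p^N)$ satisfy:

(i) if $pE^P_Gp'$, then $b_p,b_{p'}$ are conjugate,

(ii) if there is an orbit equivalence $\theta:Z_p\rightarrow Z_{p'}$ such that $\theta,\theta^{-1}$ are both $\calt$-controlled, then $pE^P_Gp'$.}

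The proof occupies {\bf (B)}--{\bf (E)}.

\medskip
{\bf (B)} We first choose the set in which the eigenvalues will lie. The next lemma is a variant of Mycielski's theorem on independent sets \cite{M}.

\stm{Lemma 3.2}{Consider countably many weakly continuous maps $r\mapsto\sigma_r$, each from some $\bbT^e$, $e\geq1$, to the probability measures on $\bbT$. There is a Cantor set $K\subseteq\bbT$ such that each of these maps satisfies
\[
\sigma_r(K\setminus\{r_1,\dots,r_e\})=0,\quad\forall r\in K^e .
\]}

{\bf Proof}. Fix one of the maps and $k\geq1$. For compact $K$, put $K(r)=\{u\in K:\min_i|u-r_i|\geq1/k\}$. Let $O$ be the set of non-empty compact $K$ with $\sigma_r(K(r))<1/k$ for all $r\in K^e$. Since the generic compact set is a Cantor set, it suffices to show that $O$ is open and dense in the Hausdorff metric.

Suppose that $K_n\rightarrow K$ and that $r^n\in K_n^e$ witnesses $K_n\notin O$. We can assume that $r^n\rightarrow r\in K^e$. Any closed neighborhood of $K(r)$ eventually contains $K_n(r^n)$, so it has $\sigma_r$-measure $\geq1/k$. Hence $K\notin O$, and $O$ is open.

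By Fubini, for almost every $(u_1,\dots,u_n)\in\bbT^n$, no $u_j$ is an atom of a measure $\sigma_r$ with the entries of $r$ among the $u_i$, $i\neq j$. Then $\{u_1,\dots,u_n\}\in O$. So $O$ is dense.\eop

For $T\in\calt$, $d\geq0$ and characters $\bar\chi=(\chi_1,\dots,\chi_d)$ of $\bbZ^2$, define a unitary operator on $L^2(X\times N^d)$ by
\begin{equation}
(U_{\bar\chi}\xi)(x,n_1,\dots,n_d)=\Big(\prod_{i=1}^d\chi_i(\bar\delta_{\pi(n_i)})\Big)\,\xi(Tx,\pi(n_1),\dots,\pi(n_d)),
\end{equation}
where $\pi,\bar\delta$ are evaluated at $(x,Tx)$. Fix an orthonormal basis $(\xi_k)_{k\geq1}$ and let $\sigma_{\bar\chi}$ be the sum of the spectral measures of the $\xi_k$ for $U_{\bar\chi}$, with weights $2^{-k}$. This measure represents the maximal spectral type of $U_{\bar\chi}$. It is weakly continuous in $\bar\chi$, because $U_{\bar\chi}$ is strongly continuous in $\bar\chi$. Identify a character $\chi$ with $(\chi(s),\chi(t))\in\bbT^2$, and for $r\in\bbT^d$ put
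\[
\sigma^{T,d}_r=\int_{\bbT^d}\sigma_{((v_1,r_1),\dots,(v_d,r_d))}\,dv .
\]
Let $K$ be given by 3.2 for the maps $r\mapsto\sigma^{T,d}_{\psi(r)}$, where $T\in\calt$, $d\geq0$, $e\geq1$ and $\psi:\bbT^e\rightarrow\bbT^d$ is a continuous homomorphism. Write $\langle K_1\rangle$ for the subgroup of $\bbT$ generated by $K_1$. Then for any partition $K=K_0\sqcup K_1$ into non-empty clopen sets,
\begin{equation}
\sigma^{T,d}_r(K_0)=0,\quad\forall T\in\calt,\ \forall d\geq0,\ \forall r\in\langle K_1\rangle^d .
\end{equation}

\medskip
{\bf (C)} We now define $Y$ and $\nu_p$. Let $I,L,m_p$ be as in 2.1. A {\it cell} consists of a {\it labeling} $\zeta\in[0,1]^I$ and a sequence of {\it particles}
\[
(\tau_k,\eta_k,\omega_k,u_k)\in(0,\infty)\times[0,1]\times2^I\times\bbT^{I^{<\bbN}},\qquad k\in\bbN .
\]
We call $\tau_k$ the {\it time}, $\eta_k$ the {\it name} and $\omega_k$ the {\it sample} of the particle. A $p$-random cell is obtained by making the following choices independently: the times $\tau_0<\tau_1<\dots$ form a Poisson process of rate $1$, each sample has distribution $m_p$, and the labeling, the names and the $u_k$ are uniformly distributed. Let $Y$ be the space of sequences of cells indexed by $l\in\bbZ$, and let $\nu_p$ be the distribution of a sequence of independent $p$-random cells.

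Put $A=\bbZ\times\bbN\times I^{<\bbN}$ and write $Y=Y_0\times\bbT^A$, where the second factor collects the coordinates $u_\alpha=u_{l,k}(\bar\imath)$, for $\alpha=(l,k,\bar\imath)\in A$. Fix a Borel injection
\[
\iota:[0,1]\times(I^{<\bbN}/L)\times[0,1]^{<\bbN}\times[0,1]^{<\bbN}\times2^{<\bbN}\rightarrow K
\]
and define $r_\alpha:Y_0\rightarrow K$ by
\[
r_{l,k,\bar\imath}=\iota\big(\eta_{l,k},\ L\bar\imath,\ \zeta_l(\bar\imath),\ \zeta_{l+1}(\bar\imath),\ \omega_{l,k}(\bar\imath)\big).
\]
Let $s$ shift the cells, so that cell $l$ of $sy$ is cell $l+1$ of $y$. Let $t$ fix the $Y_0$-coordinate and multiply each $u_\alpha$ by $r_\alpha$. These two maps commute and preserve every $\nu_p$, and $s$ is a Bernoulli shift.

\medskip
{\bf Proof of 3.1 (i)}. Let $\lambda\in L$ satisfy $\lambda m_p\sim m_{p'}$ and put $h=dm_{p'}/d(\lambda m_p)$. In each cell replace $\zeta$ by $\lambda\zeta$, replace every particle $(\tau,\eta,\omega,u)$ by
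\[
(\tau/h(\lambda\omega),\ \eta,\ \lambda\omega,\ \lambda u),
\]
and renumber the particles in the order of their new times. The particles of a $p$-random cell form a Poisson point process of intensity $d\tau\,d\eta\,dm_p\,du$, and the displayed map is a bijection taking this intensity to $d\tau\,d\eta\,dm_{p'}\,du$. (For this way of forgetting a measure but keeping its class, compare Tsirelson \cite{T}.) So we have an isomorphism $(Y,\nu_p)\rightarrow(Y,\nu_{p'})$ that commutes with $s$. It commutes with $t$ too, since the value of $r$ for the new particle at $\lambda\bar\imath$ equals its value for the old particle at $\bar\imath$. Applying it in each coordinate of $Y^N$ conjugates $b_p$ to $b_{p'}$.\eop

{\bf (D)} For $z=(x,\bar y)$, consider the countable set
\[
\Theta(z)=\{r_\alpha(\bar y_n):n\in N,\alpha\in A\}\subseteq K .
\]
It is constant on $\Gamma$-orbits, since $\{r_\alpha(y):\alpha\in A\}$ is constant on $\bbZ^2$-orbits.

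\stm{Lemma 3.3}{Let $T\in\calt$, and let $v:Z_p\rightarrow\bbT$ and $\kappa:Z_p\rightarrow K$ be Borel maps with $\kappa\circ\tilde T=\kappa$ and $v\circ\tilde T=\kappa v$. Then $\kappa(z)\in\Theta(z)$ for almost all $z$.}

{\bf Proof}. Fix a partition $K=K_0\sqcup K_1$ into non-empty clopen sets. Let $H\subseteq L^2(Y,\nu_p)$ be the closed span of the functions $h\chi$, where $\chi$ is a character of $\bbT^A$, and $h\in L^2(Y_0)$ vanishes unless $r_\alpha\in K_1$ for all $\alpha$ in the (finite) support of $\chi$. Then $H$ is $\bbZ^2$-invariant and contains the constants. Put $H_0=H\ominus\bbC$.

We have $(h\chi)\circ t=\chi((r_\alpha)_\alpha)\,h\chi$, and the multiplier lies in $\langle K_1\rangle$ wherever $h\neq0$. If $\chi\neq1$, then $(h\chi)\circ s^it^j\perp h\chi$ for $i\neq0$. So the spectral measure of $h\chi$ for $\bbZ^2$ is the product of Lebesgue measure and a measure concentrated on $\langle K_1\rangle$. On $L^2(Y_0)\ominus\bbC$, $s$ has Lebesgue spectrum and $t$ is the identity. Thus the maximal spectral type of $\bbZ^2$ on $H_0$ is absolutely continuous with respect to ${\rm Leb}\times\beta$, for some probability measure $\beta$ concentrated on $\langle K_1\rangle$.

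Next consider the subspace
\[
\h=\bigoplus_{d\geq0}\h_d\subseteq L^2(Z_p),\qquad\h_d=\bigoplus_{S\subseteq N,\,|S|=d}L^2(X)\otimes H_0^{\otimes S}.
\]
Each $\h_d$ is $\tilde T$-invariant. Listing $S$ in all possible orders embeds $\h_d$ in $L^2(X\times N^d;H_0^{\otimes d})$. There, composition with $\tilde T$ is given by formula (5), with the scalar $\chi_i(\delta)$ replaced by composition with $\delta$ in the $i$th tensor factor. By the spectral theorem for $H_0^{\otimes d}$, this operator is a direct integral of multiples of the $U_{\bar\chi}$, over a measure absolutely continuous with respect to $({\rm Leb}\times\beta)^d$. By (6), $\sigma_{\bar\chi}(K_0)=0$ for almost all $\bar\chi$. So $K_0$ is null for the $\tilde T$-spectral measure of every vector in $\h$.

On the other hand, the spectral measure of $1_{K_0}(\kappa)v$ is the distribution of $\kappa$ restricted to $K_0$. Hence $1_{K_0}(\kappa)v\perp\h$.

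Write $z=(c,u)$, with $c\in X\times Y_0^N$ and $u\in\bbT^{N\times A}$, and note that $\Theta(z)$ depends only on $c$. For a character $\chi$ of $\bbT^{N\times A}$, let $\Theta_\chi(c)\subseteq\Theta(c)$ be the finite set of the $r_\alpha(\bar y_n)$ with $(n,\alpha)$ in the support of $\chi$. The space $\h$ contains all $h(c)\chi(u)$ with $h\in L^2$ vanishing unless $\Theta_\chi(c)\subseteq K_1$. There are countably many $\chi$ and countably many clopen partitions. So for almost all $c$ and all $\chi$, the complex measure
\[
D\mapsto\int1_D(\kappa(c,u))\,v(c,u)\,\overline{\chi(u)}\,du
\]
vanishes on every proper clopen subset of $K$ that misses $\Theta_\chi(c)$. It is therefore concentrated on $\Theta_\chi(c)$. Taking $D=K\setminus\Theta(c)$, we see that all Fourier coefficients of $1_D(\kappa(c,\cdot))v(c,\cdot)$ vanish. Since $|v|=1$, the lemma follows.\eop

{\bf (E) Proof of 3.1 (ii)}. Choose $S$ in the full group of $Z_{p'}$ and $T\in\calt$ such that $\theta_1=S\theta$ conjugates $\tilde t$ to $\tilde T$. By $(*)$, $\tilde t$ fixes the function $r_\alpha(\bar y_0)$ and multiplies the function $u_\alpha(\bar y_0)$ by it. Transfer these two functions to $Z_{p'}$ by $\theta_1$ and apply 3.3. We get $r_\alpha(\bar y_0)\in\Theta(\theta_1z)=\Theta(\theta z)$ for almost all $z=(x,\bar y)$ and all $\alpha$. Using this at every point of the orbit of $z$, we obtain $\Theta(z)\subseteq\Theta(\theta z)$ from $(*)$. The same applies to $\theta^{-1}$, so
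\[
\Theta(z)=\Theta(\theta z)\quad\text{for almost all }z .
\]

The cells of $z$ are indexed by $(n,l)\in N\times\bbZ$. Almost surely the names of all particles of $z$ and the values of all its labelings are pairwise distinct, and likewise for $\theta z$. Let $\zeta_0,\zeta_1$ be the labelings of the cells $(0,0),(0,1)$ of $z$. Let $\eta$ and $\omega=\omega(z)$ be the name and sample of the first particle of the cell $(0,0)$. Compare the elements of $\iota^{-1}\Theta(z)=\iota^{-1}\Theta(\theta z)$ whose first entry is $\eta$. We find a particle of $\theta z$, with sample $\omega'$ and in some cell $(n,l)$, such that
\[
\{(L\bar\imath,\zeta_0(\bar\imath),\zeta_1(\bar\imath),\omega(\bar\imath)):\bar\imath\in I^{<\bbN}\}=\{(L\bar\imath,\zeta'_0(\bar\imath),\zeta'_1(\bar\imath),\omega'(\bar\imath)):\bar\imath\in I^{<\bbN}\},
\]
where $\zeta_0',\zeta_1'$ are the labelings of the cells $(n,l),(n,l+1)$ of $\theta z$. In particular, $\zeta_0'$ is the unique labeling of $\theta z$ with the same range as $\zeta_0$. Put
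\[
\lambda(z)=(\zeta_0')^{-1}\circ\zeta_0\in\Sym(I).
\]
Then $\lambda(z)\bar\imath\in L\bar\imath$ for all $\bar\imath$, so $\lambda(z)\in L$, as $L$ is closed. Moreover $\omega'=\lambda(z)\omega$ and $\zeta_1'\circ\lambda(z)=\zeta_1$. Since $\theta(\tilde sz)$ is in the orbit of $\theta z$, these two points have the same set of labelings. So the last equation says that $\lambda(\tilde sz)=\lambda(z)$.

As $s$ is ergodic on $Y$, the ergodic theorem shows that every $\tilde s$-invariant function is independent of $\bar y_0$. Thus $\lambda(z)$ is independent of the cell $(0,0)$ of $z$. Define $\lambda':Z_{p'}\rightarrow L$ from $\theta^{-1}$ in the same way. Then $\lambda'(z')$ is independent of the cell $(0,0)$ of $z'$.

Assume now that $p,p'$ are not $E^P_G$-equivalent. Enumerate $I$, let $[\omega]_k$ be the cylinder given by the first $k$ coordinates of $\omega$, and put
\[
D_\lambda=\{\omega\in2^I:m_{p'}([\omega]_k)/(\lambda m_p)([\omega]_k)\rightarrow0\},\qquad\lambda\in L .
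\]
The relation $\omega\in D_\lambda$ is Borel. By 2.1 (ii) and martingale convergence, $(\lambda m_p)(D_\lambda)=1$ and $m_{p'}(D_\lambda)=0$. So by independence:

\smallskip
(a) for almost all $z\in Z_p$, $\lambda(z)\omega(z)\in D_{\lambda(z)}$,

(b) for almost all $z'\in Z_{p'}$, no sample in the cell $(0,0)$ of $z'$ is in $D_{\lambda'(z')^{-1}}$.

\smallskip
\noindent Take a typical $z$, so that (a) holds at $z$ and (b) holds on the whole orbit of $\theta z$. By $(*)$, this orbit contains a point $z'$ whose cell $(0,0)$ is the cell $(n,l)$ of $\theta z$ found above. Then $\lambda'(z')=\lambda(z)^{-1}$, and the sample $\omega'=\lambda(z)\omega(z)$ violates (b). This completes the proof of 3.1.\eop

\section{Markings and relative property (T)}

{\bf (A)} Fix a free subgroup $F_2=\langle g_1,g_2\rangle$ of ${\rm SL}_2(\bbZ)$ in which every element other than $1$ is hyperbolic (a Schottky subgroup). It acts freely almost everywhere on $\bbT^2$, with Haar measure, and it acts freely on the non-trivial characters of $\bbT^2$. We identify the character group with $\bbZ^2$. Since $F_2$ is non-amenable, the pair $(\bbZ^2\rtimes F_2,\bbZ^2)$ has relative property (T), by Burger \cite{Bu}. That is, if a unitary representation of $\bbZ^2\rtimes F_2$ has a unit vector moved sufficiently little by a fixed finite generating set, then it has a non-0 $\bbZ^2$-invariant vector.

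Let $\Gamma$ act freely on $(X,\mu)$, with $F=E^X_\Gamma$. A {\it marking} of $X$ is a measure preserving map $f:X\rightarrow\bbT^2$ that sends each $F$-class injectively onto an $F_2$-invariant set. For $T\in[E^{\bbT^2}_{F_2}]$, there is then a unique $T^f\in[F]$ with $f\circ T^f=T\circ f$. In particular, $g\mapsto g^f$ is a free action of $F_2$ on $X$. We call $f$ {\it ergodic} if this action is ergodic.

Two markings $f,f'$ are {\it equivalent} if $f([x]_F)=f'([x]_F)$ for almost all $x$. This means that $f'=f\circ S$ for some $S\in[F]$, and in that case $T^{f'}=S^{-1}T^fS$. Note also that composing a marking with an orbit equivalence, or with a factor map between free actions of $\Gamma$, gives a marking.

The next lemma is the separability argument of Ioana \cite{I2} (see also \cite{GP}), in the form that we need. We give the set of markings of $X$ the separable metric
\[
\int|f-f'|\,d\mu+\sum_{i=1}^2\mu(\{x:g_i^f(x)\neq g_i^{f'}(x)\}).
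\]

\stm{Lemma 4.1}{There is $\epsilon_0>0$ such that any two ergodic markings at distance $<\epsilon_0$ are equivalent. So $X$ has only countably many ergodic markings up to equivalence.}

{\bf Proof}. Give $F\subseteq X^2$ its usual $\sigma$-finite measure. The group $F_2$ acts on $F$ by $g\cdot(x,x')=(g^fx,g^{f'}x')$, preserving this measure, and the map $(x,x')\mapsto f(x)f'(x')^{-1}\in\bbT^2$ is equivariant. Letting a character $\chi$ act as multiplication by $\chi(f(x)f'(x')^{-1})$, we obtain a unitary representation of $\bbZ^2\rtimes F_2$ on $L^2(F)$.

If $f,f'$ are close, the generators barely move the indicator function of the diagonal. So for small enough $\epsilon_0$ there is a non-0 $\bbZ^2$-invariant vector. It must be supported on $\{(x,x'):f(x)=f'(x')\}$. Thus $\{x:f(x)\in f'([x]_F)\}$ has positive measure. This set is invariant under every $g^f$, so it is conull. Hence $f([x]_F)\subseteq f'([x]_F)$, and the reverse inclusion follows by symmetry.\eop

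{\bf (B)} We next show that ergodicity of a marking survives co-inducing from an amenable group. Compare Chifan-Ioana \cite{CI} and the proof of \cite[2.3]{IKT}.

\stm{Lemma 4.2}{Let $F_2$ act freely on $X$ by elements of $[F]$, and let $E\subseteq F$ be hyperfinite. Suppose that weights $w(x,C)\geq0$ are assigned in a Borel way to the points $x$ and the $E$-classes $C\subseteq[x]_F$, with $\sum_Cw(x,C)<\infty$ and $w(gx,C)=w(x,C)$ for all $g\in F_2$. Then $w=0$ almost everywhere.}

{\bf Proof}. Otherwise, on an $F_2$-invariant set of positive measure, the classes of maximum weight form a non-empty finite set ${\cal C}(x)$, which is constant on $F_2$-orbits. For some $\gamma\in\Gamma$, the set $D$ of those $x$ with $[\gamma x]_E\in{\cal C}(x)$ has positive measure. The relation on $D$ given by ($x'\in F_2x$ and $\gamma xE\gamma x'$) is hyperfinite, and each class of $E^X_{F_2}|D$ contains only finitely many of its classes. So $E^X_{F_2}$ is hyperfinite on $D$, and hence on $F_2D$ (see \cite[1.3]{JKL}). This is impossible for a free action of a non-amenable group that preserves a finite measure.\eop

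\stm{Lemma 4.3}{Let $Z=X\times Y^N$ be co-induced as in Section 3, {\bf (A)}, with $\Delta$ amenable. If $f$ is an ergodic marking of $X$, then $f\circ\pr$ is an ergodic marking of $Z$.}

{\bf Proof}. Let $\xi\in L^2(Z)$ be invariant under the lifts of the $g^f$. Decompose $\xi(x,\cdot)=\sum_S\xi_S(x)$ according to $L^2(Y^N)=\bigoplus_S(L^2(Y)\ominus\bbC)^{\otimes S}$, where $S$ ranges over the finite subsets of $N$. Lifts permute these summands according to $\pi$. So the weights
\[
w(x,[C_n(x)]_E)=\sum_{S\ni n}\Vert\xi_S(x)\Vert^2/|S|
\]
satisfy the hypotheses of 4.2, $E$ being hyperfinite by \cite{OW}. Thus $\xi$ depends only on $x$, and so it is constant.\eop

{\bf (C)} The main result of this section is that such a co-induced action has no other ergodic markings. The resampling in the proof is the probabilistic form of Ioana's tensor length deformation \cite{I1}.

\stm{Theorem 4.4}{Let $Z=X\times Y^N$ be co-induced from any action of an amenable group $\Delta$. Then every ergodic marking $f$ of $Z$ is equivalent to $h\circ\pr$, for some ergodic marking $h$ of $X$.}

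{\bf Proof}. Let $\Delta$ act diagonally on $Y\times Y\times[0,1]$, trivially on the last factor, and consider the co-induced action on $\Omega=X\times(Y\times Y\times[0,1])^N$. For $c\in[0,1]$, let $R_c$ be the automorphism of $\Omega$ that changes $(x,\bar y,\bar y',\bar v)$ by exchanging $\bar y_n$ and $\bar y'_n$ whenever $\bar v_n<c$. It commutes with $\Gamma$. Put $\phi_0(x,\bar y,\bar y',\bar v)=(x,\bar y)$ and $\phi_c=\phi_0\circ R_c$.

Using the lifts to $Z$ of the $\Delta$-action and of the maps $C_n$, we can also view $\Omega$ as co-induced over $Z$. So $f\circ\phi_0$ is an ergodic marking by 4.3, and hence so is each $f\circ\phi_c$. As $c\rightarrow0$, $R_c$ tends weakly to the identity, so $\psi\circ\phi_c\rightarrow\psi\circ\phi_0$ in measure for every Borel function $\psi$ on $Z$. Apply this to $f$ and to the functions $\gamma_i:Z\rightarrow\Gamma$ defined by $g_i^f(z)=\gamma_i(z)z$. It follows that $f\circ\phi_c\rightarrow f\circ\phi_0$ in the metric of {\bf (A)}. By 4.1, these two markings are equivalent for some $c=1/k$, $k\in\bbN$.

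For each $j<k$, the pair $(\phi_{j/k},\phi_{(j+1)/k})$ has the same distribution on $Z^2$ as $(\phi_0,\phi_{1/k})$. So consecutive markings $f\circ\phi_{j/k}$ are equivalent, and therefore $f\circ\phi_0$ is equivalent to $f\circ\phi_1$. That is,
\[
f(\Gamma\cdot(x,\bar y))=f(\Gamma\cdot(x,\bar y'))\quad\text{for almost all }x,\bar y,\bar y' .
\]
Fixing a typical $\bar y'$, we obtain a Borel, $\Gamma$-invariant assignment of countable sets $\Phi(x)\subseteq\bbT^2$ with $f(\Gamma\cdot(x,\bar y))=\Phi(x)$ for almost all $(x,\bar y)$.

It remains to match $[x]_F$ with $\Phi(x)$ without using $\bar y$. Let $D=\{(x,u):u\in\Phi(x)\}$, with the measure obtained by integrating the counting measures of the sets $\Phi(x)$ against $\mu$. The free action $\gamma\cdot(x,u)=(\gamma x,u)$ preserves this measure. Put $w(x,u)=\nu^N(\{\bar y:f(x,\bar y)=u\})$. Since $f$ maps $\Gamma\cdot(x,\bar y)$ bijectively onto $\Phi(x)$,
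\[
\sum_{u\in\Phi(x)}w(x,u)=1,\qquad\sum_{\gamma\in\Gamma}w(\gamma x,u)=1\quad(u\in\Phi(x)).
\]
In each $\Gamma$-orbit in $D$, choose the least of the finitely many points maximizing $w$, with respect to a Borel linear ordering. This gives a Borel transversal $D_0$, whose measure is $\int_{D_0}\sum_\gamma w\circ\gamma=\int_Dw=1$.

Write $D_0$ as a disjoint union of graphs of Borel functions $h_n:X_n\rightarrow\bbT^2$, so that $\sum_n\mu(X_n)=1$. Since $F$ is ergodic, there are $S_n\in[F]$ such that the sets $S_n(X_n)$ partition $X$. Define $h(S_nx)=h_n(x)$ for $x\in X_n$. Then $h$ maps each $[x]_F$ bijectively onto $\Phi(x)$. So $h\circ\pr=f\circ S$ for some $S$ in the full group of $Z$. Thus $h\circ\pr$ is an ergodic marking equivalent to $f$, and it follows that $h$ is an ergodic marking of $X$.\eop

{\bf (D)} Finally we produce an ergodic marking. Let $\Gamma$ be non-amenable. For $E\subseteq E^X_\Gamma$, put $\varphi_E(\gamma)=\mu(\{x:\gamma xEx\})$. We use two results of \cite{IKT}, the first of which is joint with Epstein and rests on \cite{GL}.

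\medskip
(I) (\cite[3.11]{IKT}) There are a free, mixing action of $\Gamma$ and a free, ergodic action of $F_2$ on a space $X_0$, such that $R=E^{X_0}_{F_2}\subseteq E^{X_0}_\Gamma$ and $\varphi_R(\gamma)\rightarrow0$ as $\gamma\rightarrow\infty$.

(II) (\cite[3.3]{IKT}) In the setting of Section 3, {\bf (A)}, if the action of $\Gamma$ on $X$ is mixing and $\varphi_E(\gamma)\rightarrow0$ as $\gamma\rightarrow\infty$, then every co-induced action is mixing.

\medskip
Let $X_1=X_0\times(\bbT^2)^{N_0}$ be co-induced from the action of $F_2$ on $\bbT^2$, using the pair of actions in (I). It is a free, mixing action of $\Gamma$.

\stm{Proposition 4.5}{The map $f_1(x,\bar y)=\bar y_0$ is an ergodic marking of $X_1$, and for $g\in F_2$, $g^{f_1}$ is the lift of the action of $g$ on $X_0$.}

{\bf Proof}. By $(*)$, the value of $f_1$ at the point of the orbit of $(x,\bar y)$ over $gC_n(x)$ is $g\bar y_n$. These values are almost surely distinct. This gives everything except ergodicity.

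Let $\Sigma$ contain one character from each $F_2$-orbit of non-trivial characters of $\bbT^2$. Each character of $(\bbT^2)^{N_0}$ is uniquely of the form $\prod_{n\in S}\chi_n(k_n\bar y_n)$, with $S$ finite, $\chi_n\in\Sigma$ and $k_n\in F_2$. In the fiber over $x$, index this character by the finite partial function $c:k_nC_n(x)\mapsto\chi_n$ from $\Gamma x$ to $\Sigma$. By the description of $f_1$ above, $\Gamma$ carries each character to the character with the same index in the new fiber.

So if $\xi\in L^2(X_1)$ is $F_2$-invariant, its fiberwise Fourier coefficients satisfy $\hat\xi(gx,c)=\hat\xi(x,c)$ for $g\in F_2$. Apply 4.2 on $X_0$, with $E$ the equality relation and
\[
w(x,\{x'\})=\sum_{c\,:\,x'\in{\rm dom}(c)}|\hat\xi(x,c)|^2/|{\rm dom}(c)| .
\]
We find that $\xi$ depends only on $x$, so it is constant by (I).\eop

\section{Completeness}

{\bf (A)} We begin with the upper bounds, which are standard. Conjugacy is induced by an action of ${\rm Aut}(X,\mu)$. For a free, ergodic action $b$, represent its crossed product $M_b$ on $\h=L^2(X)\otimes\ell^2(\Gamma)$, with cyclic trace vector $\xi=1\otimes\delta_1$ and Cartan subalgebra $L^\infty(X)\otimes1$. The map $b\mapsto M_b$ is Borel into the standard Borel space of von Neumann algebras on $\h$ (Effros \cite{Ef}), on which $U(\h)$ acts in a Borel way.

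An isomorphism $M_b\rightarrow M_{b'}$ preserves the trace, so it is implemented by a unitary fixing $\xi$. Hence $b,b'$ are von Neumann equivalent iff $(M_b,\xi),(M_{b'},\xi)$ are in the same $U(\h)$-orbit. By Singer \cite{Si}, they are OE iff some isomorphism $M_b\rightarrow M_{b'}$ maps $L^\infty(X)$ onto itself. So $b\mapsto(M_b,L^\infty(X)\otimes1,\xi)$ reduces OE to an action of $U(\h)$ as well.

Note also that the actions $b_p$ of 3.1 come from a single Borel action and a Borel family of non-atomic invariant measures. Identify the underlying Borel space with $[0,1]$ and conjugate by the distribution functions of these measures. This makes $p\mapsto b_p$ a Borel map into $A(\Gamma,[0,1],{\rm Leb})$.

\medskip
{\bf (B) Proof of Theorem 1}. Let $X_1,f_1$ be as in 4.5. Let $B=\bbR^\Gamma$ be the Bernoulli shift whose base is the standard Gaussian measure, and put $X=X_1\times B$. This is a free, mixing action of $\Gamma$. It is co-induced over $X_1$ from the trivial group, so by 4.3, $f_1$ gives an ergodic marking $f$ of $X$.

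The automorphism $g_1$ of $\bbT^2$ is ergodic. So by \cite{OW} there is a free action of $\bbZ^2=\langle s_0,t_0\rangle$ on $\bbT^2$ with the same orbits as $g_1$. Then $s=s_0^f$ and $t=t_0^f$ generate a free action of $\bbZ^2$ on $X$. Its orbit relation $E$ satisfies $\varphi_E\leq\varphi_R$, by 4.5. This action is lifted from $X_1$, and we choose the maps $C_n$ to be lifted from $X_1$ too.

By 4.1, there is a countable set $\{h_i\}$ of representatives for the ergodic markings of $X$. Put
\[
\calt=\{t_0^{h_i}\}_i ,
\]
and let $b_p,Z_p$ be given by 3.1. Each $b_p$ is free, and it is mixing by (II). We have (i) $\Rightarrow$ (ii) by 3.1, and (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv) always holds.

(iii) $\Rightarrow$ (i): Let $\theta:Z_p\rightarrow Z_{p'}$ be an orbit equivalence. By 4.3, $f'=f\circ\pr\circ\theta^{-1}$ is an ergodic marking of $Z_{p'}$, and $t_0^{f'}=\theta\tilde t\theta^{-1}$. By 4.4, $f'$ is equivalent to some $h_i\circ\pr$. So $\theta\tilde t\theta^{-1}$ is conjugate in the full group to $t_0^{h_i\circ\pr}$, which is the lift of $t_0^{h_i}\in\calt$. Thus $\theta$ is $\calt$-controlled. The same is true of $\theta^{-1}$, and 3.1 (ii) applies.

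(iv) $\Rightarrow$ (iii): By the choice of the $C_n$, each $b_p$ is the product of $B$ with another action. So this follows from the next lemma, which together with {\bf (A)} completes the proof.\eop

\stm{Lemma 5.1}{Let $\Gamma$ act freely and ergodically on $Z$ and, diagonally, on $Z'\times B$. If $Z$ has a marking and the two actions are von Neumann equivalent, then they are {\rm OE}.}

The proof is Popa's malleability argument \cite{P2}. For subalgebras $Q,D$ of a tracial von Neumann algebra $(M,{\rm tr})$, write $Q\prec_MD$ if there are projections $e\in Q$, $e'\in D$, a $*$-homomorphism $\psi:eQe\rightarrow e'De'$ and a non-0 partial isometry $v\in eMe'$ with $xv=v\psi(x)$ for all $x\in eQe$. By \cite[2.1, 2.3]{P2}, this fails iff there are unitaries $u_n\in Q$ with $\Vert E_D(xu_ny)\Vert_2\rightarrow0$ for all $x,y\in M$, where $E_D$ is the conditional expectation. We also use that $Q\prec_MD$ implies $D'\cap M\prec_MQ'\cap M$ (Vaes \cite[Lemma 3.5]{V}), and that Cartan subalgebras $D,C$ of a ${\rm II}_1$ factor $M$ with $D\prec_MC$ are unitarily conjugate (Popa \cite[Theorem A.1]{P1}).

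\medskip
{\bf Proof of 5.1}. Identify both crossed products with $M$, and let $C=L^\infty(Z)$ and $D=L^\infty(Z'\times B)$. Let $f$ be a marking of $Z$ and let $Q\subseteq C$ be the algebra of bounded functions of $f$. Since $f$ is injective on orbits, $Q'\cap M=C$. By the facts just recalled and Singer's theorem, it is enough to show that $Q\prec_MD$. Suppose not. Then there are unitaries $u_n\in Q$ each of whose Fourier coefficients in $M=D\rtimes\Gamma$ tends to $0$ in $\Vert\cdot\Vert_2$.

Let $\tilde M=L^\infty(Z'\times B\times B)\rtimes\Gamma$. It contains $M$, built from the first copy of $B$, and the algebra $M_2$ built in the same way from the second copy. Rotating each coordinate of $B\times B=(\bbR^2)^\Gamma$ through $r$ right angles gives a continuous flow $\alpha_r$ on $\tilde M$ with $\alpha_1(M)=M_2$. Changing signs in the second copy gives an automorphism $\beta$ with $\beta|M={\rm id}$ and $\beta\alpha_r=\alpha_{-r}\beta$.

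\medskip
{\bf Claim}. {\it If $w\in\tilde M$ and $u_nw=wy_n$ for all $n$, where $y_n\in M$ and $\Vert y_n\Vert\leq1$, then $w\in M$.}

\medskip
Indeed, subtracting $E_M(w)$, we can assume that $w\perp M$. Then $w$ is in the $\Vert\cdot\Vert_2$-closed span of the products $bx$, where $x\in M$ and $b$ is a bounded function of mean $0$ of finitely many coordinates of the second copy of $B$. For two such functions, ${\rm tr}(b'^*\gamma(b))=0$ for all but finitely many $\gamma$, so $\Vert E_M(b'^*u_nb)\Vert_2\rightarrow0$. It follows that $\Vert w\Vert_2^2=\langle u_nw,wy_n\rangle\rightarrow0$, which proves the claim. In particular, $Q'\cap\tilde M=C$.

\medskip
The functions $\chi\circ f$ and the unitaries of $M$ given by the $g^f$ form a representation $\rho$ of $\bbZ^2\rtimes F_2$. Apply relative property (T) to the representation $\xi\mapsto\rho(\cdot)\,\xi\,\alpha_r(\rho(\cdot))^*$ on $L^2(\tilde M)$, for a small $r=2^{-k}$, and take the polar decomposition of a $\bbZ^2$-invariant vector. We get a non-0 partial isometry $v\in\tilde M$ with
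\[
xv=v\alpha_r(x),\quad\forall x\in Q .
\]
Then $vv^*\in Q'\cap\tilde M=C$ is fixed by $\beta$. So $\alpha_r(\beta(v^*)v)$ is a non-0 partial isometry, and it satisfies the same equation with $2r$ in place of $r$. Iterating, we can assume that $r=1$.

For $c\in C$, the element $v^*cv$ commutes with $\alpha_1(Q)$, so it is in $M_2$. If $w\in M$ is a unitary normalizing $C$ and $c_n=w^*u_nw$, then, as $vv^*\in C$,
\[
\alpha_1(u_n)(v^*wv)=v^*wc_nv=(v^*wv)(v^*c_nv).
\]
The claim, transported by $\alpha_1$, gives $v^*wv\in M_2$. Such $w$ span a weakly dense subspace of $M$, so $v^*Mv\subseteq M_2$ and thus $M\prec_{\tilde M}M_2$.

However, let $b_n$ be unitaries in the first copy of $L^\infty(B)$ that tend weakly to $0$. For $b,b'$ in that copy and $x,y\in M_2$, we have $E_{M_2}(xbb_nb'y)={\rm tr}(bb_nb')xy\rightarrow0$. By density, $M\not\prec_{\tilde M}M_2$, a contradiction.\eop

{\bf (C) Proof of Theorem 2}. Let $\Gamma=\bbZ$ act on $(X,\mu)$ by the Thue-Morse system. This is an ergodic two-point extension of the dyadic odometer, so it is measure distal. Its centralizer ${\cal C}$ in ${\rm Aut}(X,\mu)$ is generated by the shift and the exchange of the two symbols (Lema\'nczyk \cite{L}), so it is countable. By \cite{OW}, there is a free action of $\bbZ^2=\langle s,t\rangle$ on $X$ with the same orbits. Apply 3.1, with $N=\{0\}$ and $\calt=\{StS^{-1}:S\in{\cal C}\}$, to obtain transformations $b_p$ of $Z_p=X\times Y$.

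The relatively independent square of $b_p$ over $X$ has the same orbits as the diagonal action of $\bbZ^2$ on $X\times Y\times Y$. This action is ergodic, since the action on $(Y,\nu_p)$ is weakly mixing. So $b_p$ is ergodic and is a relatively weakly mixing extension of the distal system $X$. By the Furstenberg-Zimmer structure theory (see \cite[Chapters 9, 10]{G}), $X$ is therefore the maximal distal factor of $b_p$.

Hence any conjugacy $\theta$ of $b_p$ with $b_{p'}$ satisfies $\pr\circ\theta=S\circ\pr$ for some $S\in{\cal C}$. Then $\theta\tilde t\theta^{-1}$ is in the full group of $b_{p'}$ and lies over $StS^{-1}$, so it is the lift of this element of $\calt$. Thus $\theta$ is $\calt$-controlled, and similarly so is $\theta^{-1}$. By 3.1, $b_p,b_{p'}$ are conjugate iff $pE^P_Gp'$, and {\bf (A)} finishes the proof.\eop

\end{document}
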